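# A roughening transition for the integer-valued random-field Gaussian free field in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dario, Harel and Peled proved that the integer-valued Gaussian free field on $\mathbb Z^3$ in a Gaussian random field is localized at low temperature and weak disorder. They conjectured that it delocalizes at strong disorder. We prove this at every temperature, including zero. We also prove delocalization at every disorder strength once the temperature is high enough. In both regimes the heights in a box of side $L$ are of order $\sqrt L$, and the surface is uniformly close to a multiple of the real-valued ground state.

## 1. Introduction

Let $\Lambda_L=\{-L,\dots,L\}^d$, let $\eta(x)$ be independent standard Gaussians, and let $\lambda>0$. Given $\eta$, sample $\phi:\mathbb Z^d\to\mathbb Z$, vanishing outside $\Lambda_L$, with probability proportional to
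$$\exp\Big(-\beta\Big[\tfrac12\sum_e(\nabla\phi(e))^2-\lambda\sum_x\eta(x)\phi(x)\Big]\Big).$$
For $\beta=\infty$, $\phi$ is the almost surely unique minimizer of the bracket. The symbols $\mathbb P,\mathbb E$ refer to all the randomness. Let $h_L$ solve $-\Delta h_L=\eta$ in $\Lambda_L$ with zero boundary values.

**Previous results.** Dario, Harel and Peled [1] found the order of the heights for uniformly convex real-valued surfaces in every dimension. For the integer-valued model they proved:

- for $d=1,2$, the mean square height is of order $L^{4-d}$ [1, Theorem 4];
- for $d\ge3$, large $\beta$ and small $\lambda$, it is bounded [1, Theorem 5].

They left strong disorder and high temperature open for $d\geq 3$, where their estimates give only the upper bound $O(L^2)$. They conjectured a roughening transition for $d=3$ [1, §7.1]. See also [2, 3], and [4] for related physics predictions.

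To my knowledge these remain the best results for this model. Delocalization was recently proved for a one-dimensional long-range analogue [5]. The integer-valued membrane model, by contrast, is localized at every temperature in $d=3$ [6].

**Theorem 1.** *Let $d=3$. There are absolute constants $C_0,c_0>0$ with the following property. If $\beta\in(0,\infty]$ and $\lambda\ge C_0e^{-c_0/\beta}$, there is $\kappa=\kappa(\lambda,\beta)\in[\frac12,2]$ such that, for all sufficiently large $L$,*
$$\mathbb E\max_{x\in\Lambda_L}|\phi(x)-\kappa\lambda h_L(x)|^2\le C_0\lambda^2L^{1-10^{-7}}.$$

The variable $h_L(0)$ is centred Gaussian with variance of order $L$ [1, Proposition 4.1]. Hence, in this regime,
$$\mathbb E\,\phi(0)^2\sim\kappa^2\lambda^2\,\mathbb E\, h_L(0)^2\asymp\lambda^2L,$$
and $\phi(0)$ is asymptotically Gaussian. Together with [1, Theorem 5], **this proves the conjectured roughening transition**. It also gives a transition in the temperature for every small fixed $\lambda$. Moreover, $\phi/(\kappa\lambda\sqrt L)$ has the same scaling limit as $h_L/\sqrt L$, and $h_L$ is the real-valued membrane model [1, §7.2].

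The exponent is not optimized. I do not treat $d\ge4$, non-Gaussian disorder, or uniqueness of the transition point.

**Method and credit.** We induct on the size of a torus. Section 4 uses smaller tori as barriers to obtain an estimate with a poor exponent but a very small failure probability. Section 5 restores the exponent by studying the free energy.

Several ideas are borrowed. These are the use of shifts to relate energy and height fluctuations [3], doubling of variables [7], polynomial finite-range decompositions [8], renormalization of the quadratic term [9], Gaussian rotation [10], and Beck's "dangerous" events [11]. The notation $\prec$ is adapted from random matrix theory.

## 2. Preliminaries

From now on $d=3$, and $\beta<\infty$ until the last paragraph of the proof. Put
$$\varphi=\phi/\lambda,\qquad \delta=1/\lambda,\qquad b=\beta\lambda^2,\qquad \sigma=\delta+b^{-1/2},\qquad \alpha=\tfrac1{2000},\qquad \gamma=10^{-4}\alpha .$$
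Let $Q_r(x)$ be the lattice cube of radius $r$ centred at $x$, and $Q_r=Q_r(0)$. We write $\partial U$ for the outer vertex boundary, $(\cdot,\cdot)$ and $\|\cdot\|$ for the $\ell^2$ product and norm, and $\|s\|_*=\|\Delta s\|$. Constants never depend on $\lambda$ or $\beta$.

### Gibbs measures

For a finite set $U$, a real function $w$, and $\tau:\partial U\to\delta\mathbb Z$, let $\mu_U^{w,\tau}$ be the law on $\delta\mathbb Z$-valued $\varphi$ with boundary values $\tau$ and weight
$$\exp\Big(-\tfrac b2\sum_{e\cap U\ne\emptyset}(\nabla\varphi(e))^2-b\sum_U\varphi\,\Delta w\Big).$$
Our model is $\mu_{\Lambda_L}^{h_L,0}$. Let $\mathcal Z_U^w(\tau)$ be the total weight.

The weight is log-supermodular. By Holley's inequality, $\mu_U^{w,\tau}$ is stochastically increasing in $\tau$. By the Ahlswede–Daykin four functions theorem,
$$\mathcal Z^w_U(\tau)\,\mathcal Z^w_U(\tau')\le \mathcal Z^w_U(\tau\vee\tau')\,\mathcal Z^w_U(\tau\wedge\tau').\tag{2.1}$$

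Given the other heights, $X=-\frac16\Delta(\varphi-w)(x)$ has weight $e^{-3bX^2}$ on a translate of $\delta\mathbb Z$. If $X\ge t\sigma$ with $t\ge2$, subtracting a fixed element of $\delta\mathbb Z\cap[\sigma,2\sigma]$ multiplies this weight by at least $e^{3t}$. Thus
$$\mu_U^{w,\tau}\big(|\Delta(\varphi-w)(x)|\ge6t\sigma\big)\le2e^{-3t}\qquad(x\in U,\ t\ge2).\tag{2.2}$$

### The torus

Let $\mathbb T_L=(\mathbb Z/L\mathbb Z)^3$, with $L$ a power of two and Euclidean distance $|x-y|$. Let $n$ be the power of two in $[L^\gamma,2L^\gamma)$.

We consider configurations modulo constants in $\delta\mathbb Z$, with weight $W_w(\varphi)=\exp(-\frac b2\|\nabla\varphi\|^2+b(\nabla w,\nabla\varphi))$. Write $\mu^w$ and $\langle\cdot\rangle_w$ for the resulting law and expectation. For $0<\kappa\le5$ set
$$\Phi(w)=\tfrac1b\log\sum_\varphi W_w(\varphi),\qquad F(w)=F_\kappa(w)=\Phi(w)-\tfrac\kappa2\|\nabla w\|^2,\qquad\psi=\varphi-\kappa w.$$
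The function $\Phi$ is smooth, convex, even, and invariant under lattice symmetries and addition of constants. Moreover,
$$\partial_sF(w)=(\nabla s,\langle\nabla\psi\rangle_w),\qquad 
\big\langle e^{b(\nabla s,\nabla\psi)}\big\rangle_w=e^{b[F(w+s)-F(w)+\frac\kappa2\|\nabla s\|^2]}.\tag{2.3}$$

Let $u$ solve $-\Delta u=\eta-\bar\eta$ on $\mathbb T_L$, where $\bar\eta$ is the average of $\eta$. Modulo constants, $u$ is a standard Gaussian vector for the norm $\|\cdot\|_*$, and $\mathbb E(u(x)-u(y))^2\le C|x-y|$. Unless stated otherwise, $w=u$.

A *bump of scale $R$* is a function supported in a cube of radius $R\le L/10$, or, for $R=L$, any function of mean zero. By the Poincaré inequality, bumps satisfy $R^{-2}\|s\|+R^{-1}\|\nabla s\|\le C\|s\|_*$.

### Stochastic notation

Write $X\prec a$ if $\|X\|_{L^p}\le C_{p,\nu}L^\nu a$ for all $p\geq 1$ and $\nu>0$, uniformly in positions, scales and test functions. An event is *negligible* if its probability is at most $C_mL^{-m}$ for every $m$.

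The relation $\prec$ is compatible with products, conditional expectations, and maxima over polynomially many variables. It is also preserved by deterministic shifts of bounded norm. This follows from the Cameron–Martin inequality for a standard Gaussian vector $\xi$:
$$\mathbb E|X(\xi+a)|\le e^{\|a\|^2/2}\|X(\xi)\|_{L^2}.\tag{2.4}$$

We will have $\sigma\le n$. By (2.2), (2.3) and the bound $\operatorname{osc}f\le CL^2\|\Delta f\|_\infty$, all the height and free-energy differences below are $\prec L^C$. We may therefore discard negligible events when estimating them.

### Splitting the disorder

For an integer $1\le\ell\le L/128$, define a polynomial $k_\ell$ of degree $5(\ell-1)$ by
$$k_\ell(12\sin^2\vartheta)=\Big(\frac{\sin\ell\vartheta}{\ell\sin\vartheta}\Big)^{10}.$$
On $[0,12]$ we have $0\le k_\ell(t)\le\min\{1,(12/(\ell^2t))^5\}$ and $1-k_\ell(t)\le C\ell^2t$.

Put $K_\ell=k_\ell(-\Delta)$, and let $A_\ell$ be the polynomial in $\Delta$ with $-\Delta A_\ell=1-K_\ell$. Both operators have range at most $5\ell$. By Parseval's identity,
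$$\|K_\ell1_x\|\le C\ell^{-3/2},\qquad\|K_\ell(1_x-1_y)\|\le C|x-y|\ell^{-5/2},\qquad\|A_\ell1_x\|\le C\ell^{1/2}.\tag{2.5}$$
Hence, by Cauchy–Schwarz,
$$|f-K_\ell f|(x)\le C\min\Big\{\ell^2\|\Delta f\|_\infty,\ \operatorname*{osc}_{Q_{6\ell}(x)}f\Big\},\qquad|\nabla K_\ell f(x)|\le \frac C\ell\operatorname*{osc}_{Q_{6\ell}(x)}f.\tag{2.6}$$

Let $\xi=(\xi_1,\xi_2)$ be a pair of independent white noises on $\mathbb T_L$. Define
$$\omega=\mathbf A\xi=A_\ell\xi_1+\tfrac{\ell^2}{12}K_\ell\xi_2,\qquad B=1-\Delta^2\mathbf A\mathbf A^*,\qquad Js=(-\Delta s,\,12\ell^{-2}s).$$
Then $\mathbf AJs=s$, so shifting $\xi$ by $Js$ shifts $\omega$ by $s$.

Since $\ell^4t^2k_\ell(t)\le144$, we have $0\le B\le2K_\ell$. We can therefore realize, modulo constants,
$$u=v+\omega,$$
where $v$ is Gaussian with covariance $B\Delta^{-2}$ and is independent of $\xi$. We call this the *splitting at scale $\ell$*. Parseval's identity gives
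$$\mathbb E|\nabla^jv(x)|^2\le C\ell^{1-2j}\qquad(j=1,2,3).\tag{2.7}$$

For $r\le\ell$, fix a lattice-symmetric cutoff $\chi_r$, equal to $1$ on $Q_{10r}$ and supported in $Q_{20r}$, with $|\nabla^j\chi_r|\le Cr^{-j}$ for $j\le2$. Set
$$\hat w=\chi_r\cdot(w-w(0)),\qquad[w]_r^2=\|\Delta\hat w\|^2+r^{-4}\|\hat w\|^2.$$
Then $\|J\hat w\|\le12[w]_r$. By (2.7), $[v]_r$ has $L^p$ norm at most $C_p(r/\ell)^{1/2}$.

If $X(w)$ depends only on $w|_{Q_{10r}}$ modulo constants, then for deterministic $w$,
$$\mathbb E|X(\omega+w)|\le Ce^{C[w]_r^2}\|X(u)\|_{L^2}.\tag{2.8}$$
Indeed, Markov's inequality gives a realization $v_0$ of $v$ with $[v_0]_r\le C$ and $\mathbb EX(\omega+v_0)^2\le3\mathbb EX(u)^2$. Now apply (2.4) with the shift $J(\hat w-\hat v_0)$.

### From free energy to heights

**Lemma 2.** *Let $\sigma\le n$ and $L^{-1/100}\le t\le1$, and let $\ell_1\in[L^{1/10},L/128]$ be a power of two. Suppose that $(F(u+s)-F(u))_+\prec t^2R^2$ for all bumps $s$ of scale $R\ge\ell_1$ with $\|s\|_*=t$. Then*
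$$K_{\ell_1}\psi(x)-K_{\ell_1}\psi(y)\prec t|x-y|^{1/2}.$$

*Proof.* Apply the exponential Markov inequality to (2.3), for $s$ and $-s$. Since $1/b\le n^2\le t^2R^2$, we get $(\Delta s,\psi)\prec tR^2\|s\|_*$ for every bump of scale $R\ge\ell_1$.

Write $K_{\ell_1}=K_{L/128}+\sum_\ell(K_\ell-K_{2\ell})$, summing over dyadic $\ell\in[\ell_1,L/256]$. Note that $K_\ell-K_{2\ell}=-\Delta(A_{2\ell}-A_\ell)$. Apply $A_{2\ell}-A_\ell$ to $1_x$ and $1_y$ separately if $\ell\le|x-y|$, and to $1_x-1_y$ otherwise. This gives bumps of scale $11\ell$. By (2.5), the term indexed by $\ell$ contributes
$$\prec t\min\{\ell^{1/2},|x-y|\ell^{-1/2}\}.$$
Finally, $K_{L/128}(1_x-1_y)$ is the Laplacian of a bump of scale $L$, and contributes $\prec t|x-y|L^{-1/2}$. Summing proves the lemma. ∎

## 3. The inductive statement

Let $\mathsf H(L,\kappa)$ be the statement
$$\mathbb P\Big(\operatorname*{osc}_{\mathbb T_L}(\varphi-\kappa u)>L^{1/2-\alpha}\Big)\le L^{-10^5}.$$

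**Proposition 3.** *Let $L$ be a power of two larger than an absolute constant, and let $\sigma\le L^\gamma$. Suppose that $\mathsf H(L',\kappa_{L'})$ holds, with $\kappa_{L'}\in[\frac12,2]$, for every power of two $L'\in[L^{1/200},L/2]$. Then $\mathsf H(L,\kappa_L)$ holds for some $\kappa_L$ with $|\kappa_L-\kappa_{L/2}|\le CL^{-\alpha}$.*

The proof occupies Sections 3–5. We first turn $\mathsf H$ into a local maximum principle. Let $\pi(w)=\pi_{\rho,\kappa,M}(w)$ be the supremum, over $0\in U\subset Q_\rho$ and all $\tau$, of the $\mu_U^{w,\tau}$-probability that, for one of the two signs,
$$\pm(\varphi-\kappa w)(0)>\max_{\partial U}\big(\pm(\varphi-\kappa w)\big)+2M.\tag{3.1}$$
It depends only on $w|_{Q_{\rho+1}}$ modulo constants.

**Lemma 4.** *Assume $\mathsf H(L',\kappa)$, $\rho\le\ell\le L'/128$, and $M\ge\max\{\delta,L'^{1/2-\alpha}\}$. Let $\omega$ be defined at scale $\ell$ on any torus of side at least $128\ell$. Then, for deterministic $w$,*
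$$\mathbb E\,\pi(\omega+w)\le Ce^{C[w]_\rho^2}L'^{-50000}.$$

*Proof.* The law of $\omega$ on $Q_{\rho+1}$ does not depend on the torus. By (2.8), it suffices to show that $\pi(w)\le2\mu^w(\operatorname{osc}\psi>M)$ for every $w$ on $\mathbb T_{L'}$.

Fix $U$ and $\tau$, and put $m=\max_{\partial U}(\tau-\kappa w)$. Sample $\varphi'$ from $\mu^w$, choosing the representative with $\min_{\partial U}(\varphi'-\kappa w)\in[m,m+\delta)$. Its boundary values dominate $\tau$, so its restriction to $U$ stochastically dominates $\mu_U^{w,\tau}$. If $(\varphi'-\kappa w)(0)>m+2M$, then $\operatorname{osc}(\varphi'-\kappa w)>M$. The other sign is symmetric. ∎

**Lemma 5.** *If $L$ is large, $\delta\le L^{1/4}$, and both $\mathsf H(L,\kappa)$ and $\mathsf H(2L,\kappa')$ hold, then $|\kappa-\kappa'|\le CL^{-\alpha}$.*

*Proof.* Take $\rho=\ell=L/128$ and $M=(2L)^{1/2-\alpha}$. Dudley's entropy bound gives $\mathbb E\operatorname{osc}_{Q_{\rho+1}}\omega\le C\rho^{1/2}$. So for a large constant $C_1$, the field $w=\omega-C_1\rho^{-3/2}|x|^2$ satisfies $w(0)\ge\max_{\partial Q_\rho}w+\rho^{1/2}$ with probability at least $1/2$. By Lemma 4, some such realization has $\pi(w)<1/2$ for both $\kappa$ and $\kappa'$.

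Take $U=Q_\rho$ and $|\tau-\kappa w|\le\delta$. Some configuration $\varphi$ avoids (3.1) for both coefficients. The first coefficient gives $|\varphi(0)-\kappa w(0)|\le3M$. The second, with the sign of $\kappa-\kappa'$, then gives $|\kappa-\kappa'|\rho^{1/2}\le6M$. ∎

## 4. A crude estimate

Let $\mathsf Y(\epsilon,R_0,\kappa)$ be the statement that $\psi=\varphi-\kappa u$ satisfies
$$\psi(x)-\psi(y)\prec\epsilon\,(|x-y|+R_0)^{1/2}.$$

**Proposition 6.** *Under the hypotheses of Proposition 3, $\mathsf Y(L^{-\gamma},L^{1/2},\kappa)$ holds with $\kappa=\kappa_{L/2}$.*

### Singular points

Let $\rho_0$ be the least power of two that is at least $L^{1/200}$. The *admissible scales* are the numbers $\rho=\rho_0n^j\le L/n^2$ with $j\ge0$. There are boundedly many. For each of them put
$$\ell=\rho n,\qquad L'=128\ell,\qquad\kappa'=\kappa_{L'},\qquad M=L'^{1/2-\alpha}.$$
Since $\alpha/200=50\gamma$, we have $M\le Cn^{-49}\rho^{1/2}$. By Lemma 5, $|\kappa-\kappa'|\le Cn^{-50}$.

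Let $\mathcal Q_\rho$ be the set of harmonic polynomials $q$ of degree at most two with
$$q(0)=0,\qquad|\nabla q(0)|\le\rho^{-1/2},\qquad|\nabla^2q|\le\rho^{-3/2}.$$
They are also discretely harmonic, and $[q]_\rho\le C$. Fix a symmetric subset of at most $CL^4$ elements that is $1$-dense for the uniform norm on $Q_{\rho+1}$.

Call $x$ *$\rho$-singular for $w$* if $\pi_{\rho,\kappa',M}(w(x+\cdot)+q/\kappa')>L^{-100}$ for some $q$ in this subset. Lemma 4 and Markov's inequality give
$$\mathbb P(x\text{ is $\rho$-singular for }\omega+w)\le L^{-140}\quad\text{if }[w(x+\cdot)]_\rho\le1.\tag{4.1}$$

Call $w$ *typical* if $|w(x)-w(y)|\le n|x-y|^{1/2}$ for all $x,y$. Suppose that $w$ is typical, $x$ is not $\rho$-singular, and $x\in U\subset Q_\rho(x)$. Adding a harmonic function to $w$ does not change $\mu_U^{w,\tau}$. Hence, for every $\tau$, with $\mu_U^{w,\tau}$-probability at least $1-CL^{-96}$,
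$$\pm\psi(x)\le\max_{z\in\partial U}\big(\pm\psi(z)-q(z-x)\big)+n^{-40}\rho^{1/2}\quad\text{for both signs and all }q\in\mathcal Q_\rho.\tag{4.2}$$
The error term absorbs $2M$, the spacing of the subset, and the replacement of $\kappa'$ by $\kappa$.

Let $S$ be smooth, with $|\nabla S(x)|\le\rho^{-1/2}$ and $|\nabla^2S(x)|\le\rho^{-3/2}$. Apply (4.2) to the harmonic part of its second-order Taylor polynomial at $x$. We obtain $z\in\partial U$ with
$$(\pm\psi-S)(z)-(\pm\psi-S)(x)\ge-\tfrac16\Delta S(x)|z-x|^2-C\rho^3\sup_{[x,z]}|\nabla^3S|-n^{-40}\rho^{1/2}.\tag{4.3}$$

Call $w$ *$k$-sparse* if it is typical and there is a set $Z$ of at most $k$ points with the following property: for every admissible $\rho$, all $\rho$-singular points lie within distance $100\rho n$ of $Z$. For every $m$ there is $k$ such that
$$\mathbb P(u\text{ is not $k$-sparse})\le C_mL^{-m}.\tag{4.4}$$

To see this, split $u$ at scale $\ell=\rho n$. Outside a negligible event, $u$ is typical and $[v(x+\cdot)]_\rho\le1$ for all $x$. Given such a $v$, points at mutual distances greater than $100\ell$ are singular independently. By (4.1), the probability of finding $m$ such singular points is at most $L^{-137m}$. Now take a maximal separated set of singular points at each scale.

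### Doubling of variables

**Lemma 7.** *Fix $k$, and let $L$ be large depending on $k$. If $w$ is $k$-sparse and has no $\rho_0$-singular point, then*
$$|\langle\psi(x)-\psi(y)\rangle_w|\le n^{-1}|x-y|^{1/2}+L^{1/30}\qquad\text{for all }x,y.$$

*Proof.* With $\mu^w$-probability at least $1-L^{-90}$, we have $\|\Delta\psi\|_\infty\le n^2$, and (4.2) holds with $U=Q_\rho(x)$ for every nonsingular pair $(x,\rho)$. By (2.2), the complementary event contributes at most $1$ to the expectation. It therefore suffices to show that every $\psi$ with these two properties satisfies
$$m_*:=\max_{x,y}\big(\psi(x)-\psi(y)-n^{-1}|x-y|^{1/2}\big)\le L^{1/40}.$$
Let the maximum be attained at $(x_0,y_0)$, and put $D=|x_0-y_0|$.

*Small $D$.* Suppose $D\le L^{1/100}$. Apply (2.6) with $\ell=\lceil C_1L^{1/100}\rceil$ to get
$$m_*\le C\ell^2n^2+C(D/\ell)(m_*+\ell^{1/2}).$$
For a large constant $C_1$, this gives $m_*\le L^{1/40}$.

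*Large $D$.* We show that $D>L^{1/100}$ is impossible for large $L$. Suppose it occurs along a sequence $L\to\infty$. Lift everything periodically to $\mathbb Z^3$, keeping $|x_0-y_0|=D$. On the points of $D^{-1}\mathbb Z^3$ in the ball $\mathbb B=\{|z|\le1/4\}$, define
$$f_L(z)=\frac{\psi(x_0+Dz)-\psi(x_0)}{n^{-1}D^{1/2}},\qquad g_L(z)=\frac{\psi(y_0)-\psi(y_0+Dz)}{n^{-1}D^{1/2}}.$$
With $\mathbf e=(x_0-y_0)/D$, maximality gives
$$f_L(z)+g_L(z')\le|\mathbf e+z-z'|^{1/2}-1.\tag{4.5}$$
In particular, both functions are bounded above.

Pass to a subsequence along which $\mathbf e$ converges and both hypographs converge in the Kuratowski sense. The limits are hypographs of upper semicontinuous functions $f,g:\mathbb B\to[-\infty,C]$, which also satisfy (4.5).

We claim that every polynomial $P$ with constant negative Laplacian satisfies
$$-P(0)\le\max_{\partial\mathbb B}(f-P).\tag{4.6}$$
Put $r_0=\rho_0n^3$ and
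$$S(x)=\frac1n\Big[D^{1/2}P\Big(\frac{x-x_0}D\Big)-\frac1{\log L}\sum_{z\in Z,\ |z-x_0|\le2D}(|x-z|^2+r_0^2)^{1/4}\Big].$$
The sum has at most $Ck$ terms. In $\mathbb R^3$,
$$\Delta(|x|^2+r_0^2)^{1/4}\ge\tfrac34(|x|^2+r_0^2)^{-3/4}.$$
For a lattice point $x\in x_0+D\mathbb B$, let $t=\min\{D,r_0+\operatorname{dist}(x,Z)\}$. With constants depending on $P$ and $k$,
$$-\Delta S(x)\ge\frac{c\,t^{-3/2}}{n\log L},\qquad|\nabla^jS|\le \frac Cn\,t^{1/2-j}\quad(j=1,2,3),$$
where the second bound holds within distance $t/4$ of $x$.

Choose the admissible scale $\rho\in(t/n^4,t/n^3]$. Either $\rho=\rho_0$, or $\operatorname{dist}(x,Z)\ge t/2\ge\rho n^3/2$. In both cases $x$ is not $\rho$-singular, so (4.3) applies. Its first term is at least $cn^{-7}\rho^{1/2}/\log L$, and it exceeds the second term by a factor of at least $cn^3/\log L$. So the right side of (4.3) is positive.

It follows that the maximum of $\psi-S$ over $x_0+D\mathbb B$ is attained within distance $o(D)$ of the boundary sphere. The sum over $Z$ contributes $o(n^{-1}D^{1/2})$ to $S$. Passing to the limit gives (4.6).

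Harmonic polynomials are dense in $C(\partial\mathbb B)$, and $f$ is a decreasing limit of continuous functions. Apply (4.6) to $P=H+\nu(\frac1{16}-|z|^2)$, where $H$ is a harmonic polynomial with $H\ge f$ on $\partial\mathbb B$, and let $\nu\downarrow0$. This shows that $f$ has nonnegative average on $\partial\mathbb B$. The same holds for $g$.

Now take $z'=z-2(z\cdot\mathbf e)\mathbf e$ in (4.5) and average over the sphere. By strict concavity of the square root,
$$0\le\operatorname*{avg}_{z\in\partial\mathbb B}\big[(1+2z\cdot\mathbf e)^{1/2}-1\big]<0,$$
a contradiction. ∎

### Proof of Proposition 6

We remove the $\rho_0$-singular points at a small cost in free energy. Fix $m$. Split $u$ at scale $\ell_0=\rho_0n$, and partition the torus into blocks of side $\ell_0$. Discarding a negligible event, assume $[v(x+\cdot)]_{\rho_0}\le1$ for all $x$.

Given $v$, the event $E_x$ that $x$ is $\rho_0$-singular depends only on $\xi$ in a set $I_x$ of at most $C$ blocks near $x$. Call $x$ *dangerous* if
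$$\mathbb P(E_x\mid v,\xi|_I)>L^{-4}\quad\text{for some }I\subset I_x.$$
By (4.1), this has probability at most $CL^{-136}$ given $v$. Let $I^*$ be the union of the sets $I_x$ over dangerous $x$. As in the proof of (4.4), $|I^*|\le Cm$ except with probability $C_mL^{-m}$.

Obtain $u'$ from $u$ by resampling $\xi$ in $I^*$. Given $(v,\xi)$, each $x$ is $\rho_0$-singular for $u'$ with probability at most $L^{-4}$. For dangerous $x$ this is (4.1), and for other $x$ it holds by definition. So $u'$ has no $\rho_0$-singular point with conditional probability at least $1-1/L$.

Resampling a deterministic set of blocks preserves the law of $u$. A union bound over the possible sets and (4.4) therefore give $k=k(m)$ with
$$\mathbb P(|I^*|\le Cm,\ u'\text{ is not $k$-sparse})\le C_mL^{-m}.$$
Thus, except with probability $C_mL^{-m}$, the field $u$ is typical and there exists $u'$ that satisfies the hypotheses of Lemma 7 and differs from $u$ at no more than $C_m\ell_0^3$ sites.

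Both fields are typical, so $\|u-u'\|_\infty\le C_mn\ell_0$. By (2.2) and (2.3), $|\partial F/\partial w(x)|\le C(\sigma+\|\Delta w\|_\infty)$. Hence, whenever $\|s\|_*\le1$,
$$|F(u-s)-F(u'-s)|\le C_mn^2\ell_0^4\le L^{1/40}.$$

Let $s$ be a bump of scale $R\ge L^{1/10}$ with $\|s\|_*=1/n$. Convexity of $\Phi$ and Lemma 7 give
$$F(u')-F(u'-s)\le-(\Delta s,\langle\psi\rangle_{u'})+\tfrac\kappa2\|\nabla s\|^2\le CR^2/n^2.$$
Since $m$ was arbitrary, $(F(u)-F(u-s))_+\prec R^2/n^2$. By (2.4), the same holds for $(F(u+s)-F(u))_+$.

Apply Lemma 2 with $t=1/n$ and $\ell_1\asymp L^{1/10}$. By (2.6) and (2.2), the remainder $\psi-K_{\ell_1}\psi$ is $\prec nL^{1/5}\le L^{1/4-\gamma}$. ∎

## 5. Improving the exponent

**Proposition 8.** *Fix $a\in(0,10^{-3}]$ and put $\epsilon=L^{-a}$. Suppose that $\sigma\le n$, $\kappa\in[\frac14,4]$, $L^{1/2}\le R_0\le L^{3/4}$, and $\mathsf Y(\epsilon,R_0,\kappa)$ holds. Then $\mathsf Y(\epsilon^{1.05},R_0\epsilon^{-10},\kappa')$ holds for a deterministic $\kappa'$ with $\kappa'-\kappa\prec\epsilon$.*

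We work under these hypotheses until the proposition is proved. Constants may depend on $a$.

### Influences

For a cube $Q$, write $u=u_Q+u^Q$, where $u_Q$ is the $\|\cdot\|_*$-orthogonal projection of $u$ onto functions supported in $Q$. The two parts are independent. The *influence* of $Q$ on $F$ is
$$f_Q=F(u)-\mathbb E[F(u)\mid u^Q].$$
The function $F-f_Q$ is unchanged when $u$ is modified inside $Q$. If $Q\subset Q'$, then $\|f_Q\|_{L^p}\le2\|f_{Q'}\|_{L^p}$.

Let $\mathsf I(\iota,R_1,\kappa_1)$ be the statement that the influence of $Q_R$ on $F_{\kappa_1}$ is $\prec\iota R^2$ for $R_1\le R\le L/100$.

Apply the Gaussian Poincaré inequality $\|X-\mathbb EX\|_{L^p}\le C_p\|\,|\nabla X|\,\|_{L^p}$ [10] in the variable $u_{Q_R}$. By (2.3), the gradient of $F$ in this variable has norm at most $CR^{3/2}\langle\operatorname{osc}_{Q_{R+1}}\psi\rangle_u$. Hence
$$\mathsf I(\epsilon,R_0,\kappa)\text{ holds.}\tag{5.1}$$

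By the same argument, the influence of $Q_R$ on $\frac12\|\nabla u\|^2$ is $\prec R^2$. Its $L^2$ norm is also at least $cR^2$. To see this, take $s$ supported in $Q_R$ with $\|s\|_*=1$ and $\|\nabla s\|^2\ge cR^2$. The covariance of this influence with $(\Delta u,\Delta s)^2$ equals $\|\nabla s\|^2$.

Now suppose that $\mathsf I(\iota,R_1,\kappa_1)$ holds, and split $u$ at a scale $\ell\in[R_1,L/600]$. Let $V$ be a cube of radius at most $2R$, or the whole torus if $R=L$, where $R\ge\ell$. Let $\mathcal G$ be the $\sigma$-algebra generated by $v$ and $\xi|_{V^c}$. Then
$$F_{\kappa_1}(u)-\mathbb E[F_{\kappa_1}(u)\mid\mathcal G]\prec\iota R^2(\ell/R)^{1/2}.\tag{5.2}$$

Indeed, reveal $\xi|_V$ in $O((R/\ell)^3)$ blocks of side at most $\ell$. Resampling one block changes $u$ only in a cube of radius $6\ell$. So each martingale difference $d_i$ is $\prec\iota\ell^2$. Burkholder's inequality $\|\sum d_i\|_{L^p}^2\le C_p\sum\|d_i\|_{L^p}^2$, valid for $p\geq2$, gives (5.2).

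### Influences are local up to a quadratic error

**Lemma 9.** *Let $R_0\le r\le L/100$ and $0<\kappa_1\le5$. Let $f$ be the influence of $Q_r$ on $F_{\kappa_1}$, and let $\bar f$ be its conditional expectation given $u|_{Q_{10r}}$ modulo constants. Then $f-\bar f\prec\epsilon^2r^2$.*

*Proof.* Functions supported in $Q_r$ are $\|\cdot\|_*$-orthogonal to functions vanishing on $Q_{10r}$. Resample the components of $u$ in these two subspaces independently. This produces four fields
$$u_{ij}=u+i\zeta+j\zeta'\qquad(i,j\in\{0,1\}),$$
each distributed as $u$, with $\zeta$ supported in $Q_r$ and $\zeta'$ vanishing on $Q_{10r}$.

Since $(\nabla\zeta,\nabla\zeta')=0$, we have $f-\bar f=\mathbb E[X\mid u]$, where
$$X=\Phi(u_{00})+\Phi(u_{11})-\Phi(u_{01})-\Phi(u_{10}).$$
The law of $X$ is symmetric, so an upper bound on $X$ suffices. We obtain one by exchanging the interiors of two surfaces that cross.

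Let $\Sigma_1=Q_{2r}\setminus Q_{2r-1}$ and $\Sigma_2=Q_{8r+1}\setminus Q_{8r}$. Fix $x_0\in\Sigma_2$ and $m\in\delta\mathbb Z$. Let $\mathcal C$ be the set of pairs $(\varphi,\varphi')$ with
$$\varphi(x_0)=-m,\qquad\varphi'(x_0)=0,\qquad\varphi\ge\varphi'\text{ on }\Sigma_1,\qquad\varphi\le\varphi'\text{ on }\Sigma_2.$$
We claim that
$$\sum_{\mathcal C}W_{u_{00}}(\varphi)W_{u_{11}}(\varphi')\le e^{b[\Phi(u_{01})+\Phi(u_{10})]}.\tag{5.3}$$

Fix both configurations off the annulus $U=Q_{8r}\setminus Q_{2r}$. The four functions $\Delta u_{ij}$ agree on $U$, so (2.1) applies to the sum over the values in $U$. The maximum of the two boundary conditions equals $\varphi$ on the inner side and $\varphi'$ on the outer side. The minimum is the opposite combination.

Inside $Q_{2r}$ the function $\Delta u_{ij}$ depends only on $i$, and outside $Q_{8r}$ it depends only on $j$. The two combinations therefore carry the weights $W_{u_{01}}$ and $W_{u_{10}}$. Exchanging interiors is injective, and the values at $x_0$ are prescribed. This proves (5.3).

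To force a crossing, fix $\nu\in(0,a)$ and put $T=L^\nu\epsilon r^{1/2}$. Let $s$ equal $T$ on $Q_{3r}$ and vanish outside $Q_{6r}$, with $|\nabla^js|\le CTr^{-j}$ for $j\le2$. Then $\|s\|_*\le C$. By $\mathsf Y(\epsilon,R_0,\kappa)$ and (2.4), outside a negligible event,
$$\Big\langle\operatorname*{osc}_{Q_{10r}}(\varphi-\kappa w)\Big\rangle_w\le T/200\qquad\text{for }w\in\{u,\ u+s,\ u_{11}\}.$$

Choose $m$ with $|m-\kappa T/2|\le\delta$, and note that $\delta\le T/100$. Sample $\varphi$ from $\mu^{u+s}$ and $\varphi'$ from $\mu^{u_{11}}$ independently, pinned at $x_0$ as above. With probability at least $1/4$, both oscillations are at most $T/100$. On this event,
$$|\varphi-\varphi'-(\kappa s-m)|\le T/50\quad\text{on }\Sigma_1\cup\Sigma_2,$$
so the pair lies in $\mathcal C$. On the same event, $(\nabla s,\nabla\varphi)\le\kappa(\nabla s,\nabla u)+CT^2r$.

By convexity, $\Phi(u+s)\ge\Phi(u)+\kappa(\nabla s,\nabla u)-CT^2r$. Since $W_u(\varphi)=W_{u+s}(\varphi)e^{-b(\nabla s,\nabla\varphi)}$, the left side of (5.3) is at least
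$$\tfrac14e^{b[\Phi(u_{00})+\Phi(u_{11})-CT^2r]}.$$
Thus $X\le CT^2r+b^{-1}\log4\le CL^{2\nu}\epsilon^2r^2$. As $\nu$ was arbitrary, the lemma follows. ∎

### Renormalizing the coefficient

Put $N=\epsilon^{-1/80}$.

**Lemma 10.** *Suppose that $\mathsf I(\iota,R_1,\kappa_1)$ holds, with $\epsilon^{1.9}\le\iota\le\epsilon$, $R_0\le R_1\le L^{0.8}$ and $\kappa_1-\kappa\prec\epsilon$. Then there is a deterministic $\kappa_2$, with $\kappa_2-\kappa_1\prec\iota$, such that*
$$\mathsf I(\iota',R_1N^5,\kappa_2)\text{ holds},\qquad\iota'=\iota N^{-1/2}+\epsilon^2N^8.$$

*Proof.* Write $F=F_{\kappa_1}$. Fix $R\in[R_1N^5,L/100]$ and put
$$\ell=\lceil R/N\rceil,\qquad r=\lceil R/N^5\rceil,\qquad\theta=(r/\ell)^{1/2}\asymp N^{-2}.$$
Split $u$ at scale $\ell$, and define $\mathcal G$ as in (5.2) with $V=Q_{2R}$. Set $\Gamma(s)=\mathbb E[\partial_sF(u)\mid\mathcal G]$.

*Step 1: localization.* Let $s$ be supported in $Q_r(z)$, with $z\in Q_{3R/2}$. Then $\partial_sF=\partial_sf_{Q_r(z)}$. Gaussian integration by parts in $\xi|_V$ gives
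$$\Gamma(s)=\mathbb E[f_{Q_r(z)}\cdot(\xi,Js)\mid\mathcal G]\prec\iota r^2\|s\|_*.\tag{5.4}$$

Fix a lattice-symmetric $g\ge0$ supported in $Q_r$, with $\sum g=1$ and $|\nabla^jg|\le Cr^{-3-j}$ for $j\le2$. Put $g_z=g(\cdot-z)$, so that $\|g_z\|_*\le Cr^{-7/2}$.

Use Lemma 9 to replace the influence in (5.4) by its local version. The resulting integrand does not depend on $\xi|_{V^c}$. Therefore
$$\Gamma(g_z)-y(v(z+\cdot))\prec\epsilon^2r^{-3/2},\qquad\text{where }y(w)=\mathbb E[\bar f(\omega+w)\,(\xi,Jg)].\tag{5.5}$$

*Step 2: Taylor expansion.* By the Cameron–Martin formula,
$$y(w)=\mathbb E\Big[\bar f(\omega)\,(\xi-J\hat w,Jg)\,e^{(\xi,J\hat w)-\|J\hat w\|^2/2}\Big].$$
Applying (2.8) to $\bar f^2$ gives $\|\bar f(\omega)\|_{L^2}\prec\iota r^2$. By Cauchy–Schwarz, the first two derivatives of $y$, measured in the seminorm $[\cdot]_r$, are $\prec\iota r^{-3/2}$ uniformly on $\{[w]_r\le2\}$.

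The function $y$ is odd and invariant under the lattice symmetries fixing $0$. In particular, $y(w)=0$ whenever $w(-x)=-w(x)$ for all $x$. On quadratic forms $q$, cubic symmetry forces
$$\mathrm Dy(0)[q]=-c_R\Delta q$$
for a deterministic number $c_R$. Since $[\,|x|^2]_r\le Cr^{3/2}$, we have $c_R\prec\iota$.

Decompose $w=v(z+\cdot)-v(z)$ into its odd and even parts $w_o,w_e$ under $x\mapsto-x$. Let $q$ be the quadratic form built from the centred second differences of $v$ at $z$, so that $\Delta q=\Delta v(z)$. By (2.7) and the discrete Taylor formula,
$$[w_o]_r\prec\theta,\qquad[w_e]_r\prec\theta^3,\qquad[w_e-q]_r\prec\theta^5.$$
These seminorms are at most $1$ outside a negligible event. Since $y(w_o)=0$, we have $y(w)=\int_0^1\mathrm Dy(w_o+tw_e)[w_e]\,dt$. Hence $y(w)-\mathrm Dy(0)[q]\prec\iota r^{-3/2}\theta^4$. With (5.5), this gives
$$\Gamma(g_z)+c_R\Delta v(z)\prec\ell^{-3/2}(\iota\theta+\epsilon^2\theta^{-3}).\tag{5.6}$$

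*Step 3: smooth directions.* Let $s$ be deterministic and supported in $Q_{5R/4}$, with
$$\|s\|_\infty+\ell^2\|\nabla^2s\|_\infty\le R^{1/2}.\tag{5.7}$$
Put $s'=s-g*s$, so that $s=\sum_zs(z)g_z+\sum_zs'g_z$.

By symmetry of $g$, we have $|\nabla^js'|\le Cr^{2-j}R^{1/2}\ell^{-2}$ for $j\le2$. Thus $\|s'g_z\|_*\le Cr^{-3/2}R^{1/2}\ell^{-2}$. Each sum has $O(R^3)$ nonzero terms. Using (5.6) for the first sum and (5.4) for the second,
$$\Gamma(s)-c_R(\nabla s,\nabla v)\prec R^{7/2}\ell^{-3/2}(\iota\theta+\epsilon^2\theta^{-3})\le C\iota'R^2.$$

Set $F'=F_{\kappa_1+c_R}$. Since $\mathbb E[\nabla u\mid\mathcal G]=\nabla v$ on the support of $\nabla s$, the last estimate says that
$$\mathbb E[\partial_sF'(u)\mid\mathcal G]\prec\iota'R^2.\tag{5.8}$$
Because $c_R\prec\iota$, the statement $\mathsf I(\iota,R_1,\kappa_1+c_R)$ holds too. So (5.2) gives
$$F'(u)-\mathbb E[F'(u)\mid\mathcal G]\prec\iota'R^2.\tag{5.9}$$

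*Step 4: resampling $Q=Q_R$.* Let $\tilde u_Q$ be an independent copy of $u_Q$. For $t\in[0,\pi/2]$, define
$$u_t=u^Q+u_Q\cos t+\tilde u_Q\sin t,\qquad\xi_t=\xi+\mathbf A^*\Delta^2(u_t-u),\qquad v_t=v+B(u_t-u).$$
Then $u_t=v_t+\mathbf A\xi_t$, and $\xi_t=\xi$ outside $V$.

A covariance computation shows that $\xi-\mathbf A^*\Delta^2u$ is independent of $u$. Also, $u_t$ has the law of $u$ and is independent of $\dot u_t$. It follows that $(v_t,\xi_t)$ has the law of $(v,\xi)$ and is independent of $\dot v_t=B\dot u_t$.

The function $\dot v_t$ is supported in $Q_{5R/4}$. Modulo constants, its covariance is at most that of $Bu$, and hence at most that of $v$. Comparing with a point just outside its support, and using (2.7), we get
$$\|\dot v_t\|_\infty+\ell^2\|\nabla^2\dot v_t\|_\infty\prec R^{1/2}.$$

Write $\mathbb E[F'(u)\mid\mathcal G]=G(v,\xi|_{V^c})$. Condition on $\dot v_t$, normalize it to satisfy (5.7), and apply (5.8). This gives
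$$\frac d{dt}G(v_t,\xi|_{V^c})\prec\iota'R^2.$$
Integrate in $t$, and use (5.9) at both endpoints. We obtain $F'(u)-F'(u_{\pi/2})\prec\iota'R^2$. Averaging over $\tilde u_Q$ shows that the influence of $Q_R$ on $F'$ is $\prec\iota'R^2$.

*Step 5: one coefficient for all radii.* Consider the radii $R=2^{-j}L/100$ in the allowed range. The influence of $Q_R$ is $\prec\iota'R^2$ for both coefficients $\kappa_1+c_R$ and $\kappa_1+c_{2R}$. Its influence on $\frac12\|\nabla u\|^2$ has $L^2$ norm at least $cR^2$. Hence $c_R-c_{2R}\prec\iota'$.

There are $O(\log L)$ such radii, so $\kappa_2=\kappa_1+c_{L/100}$ works for all of them. Other radii follow by inclusion of cubes. ∎

### Proof of Proposition 8

Start from (5.1) and apply Lemma 10 a total of $144$ times. Since $N^{-1/2}=\epsilon^{1/160}$ and $\epsilon^2N^8=\epsilon^{1.9}$, we obtain $\mathsf I(\epsilon^{1.9},R_0\epsilon^{-9},\kappa')$ with $\kappa'-\kappa\prec\epsilon$.

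Let $s$ be a bump of scale $R\ge R_0\epsilon^{-9.5}$ with $\|s\|_*=t:=\epsilon^{1.05}$. Split $u$ at scale $\ell=\lceil R\epsilon^{1/2}\rceil$, and choose $V$ in (5.2) to contain the support of $Js$. Then
$$F_{\kappa'}(u)-\mathbb E[F_{\kappa'}(u)\mid\mathcal G]\prec\epsilon^{2.15}R^2\le t^2R^2.$$

The shift $\xi\mapsto\xi+Js$ has norm at most $C(R/\ell)^2t\le C$. It turns $u$ into $u+s$ and leaves $\mathcal G$-measurable variables unchanged. By (2.4),
$$F_{\kappa'}(u+s)-F_{\kappa'}(u)\prec t^2R^2.$$

Apply Lemma 2 to $\psi'=\varphi-\kappa'u$, with $\ell_1\asymp R_0\epsilon^{-9.5}$. Since $\kappa'-\kappa\prec\epsilon$, the statement $\mathsf Y(\epsilon,R_0,\kappa')$ holds. So (2.6) bounds the remainder:
$$\psi'-K_{\ell_1}\psi'\prec\epsilon\ell_1^{1/2}\le Ct(R_0\epsilon^{-10})^{1/2}.\qquad∎$$

### Proof of Proposition 3

Start from Proposition 6. Apply Proposition 8 with $a=a_j=1.05^j\gamma$, for as long as $a_j\le10^{-3}$. The number of applications is an absolute constant.

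The exponents used sum to at most $0.021$, so $R_0$ never exceeds $L^{0.71}$. The coefficient changes by $o(1)$, so it stays in $[\frac14,4]$. We obtain $\kappa_L$ with
$$\operatorname{osc}(\varphi-\kappa_Lu)\prec L^{1/2-2\alpha}.$$
All constants are absolute, so $\mathsf H(L,\kappa_L)$ holds once $L$ exceeds an absolute constant. Lemma 5 gives the bound on $\kappa_L-\kappa_{L/2}$. ∎

## 6. Proof of Theorem 1

### Starting the induction

We need a power of two $L_0$, larger than a suitable absolute constant, such that
$$\sigma\le L_0^\gamma,\qquad\mathsf H(L,1)\text{ holds for all powers of two }L\in[L_0^{1/200},L_0].\tag{6.1}$$
Given (6.1), Proposition 3 applies successively to $2L_0,4L_0,\dots$. The coefficients stay within $CL_0^{-\alpha}\le\frac12$ of $1$. They converge to some $\kappa\in[\frac12,2]$, and $|\kappa-\kappa_L|\le CL^{-\alpha}$ for $L\geq L_0$.

*High temperature.* Put $c_0=\gamma/8$. Let $\beta\le\beta_0$, where $\beta_0$ is a small absolute constant, and let $\lambda\ge e^{-c_0/\beta}$. Take $L_0$ to be the largest power of two not exceeding $e^{1/(4\beta)}$. Then $\sigma=(1+\beta^{-1/2})/\lambda\le L_0^\gamma$.

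For $L\le L_0$, pin $\varphi(0)=w(0)=0$. Poisson summation shows that $\sum_\varphi e^{-b\|\nabla(\varphi-w)\|^2/2}$ is a constant multiple of
$$\sum_{m\in\mathbb Z^{\mathbb T_L\setminus\{0\}}}e^{-2\pi^2(m,G_0m)/\beta}\,e^{2\pi i\lambda(m,w)},$$
where $G_0\ge\frac1{12}$ is the inverse of the pinned operator $-\Delta$. The terms with $m\ne0$ have total modulus at most $(1+3e^{-1/\beta})^{L^3}-1\le\frac12$. Hence $e^{b[F_1(w+s)-F_1(w)]}\le3$ for all $w$ and $s$.

Use (2.3) with $-\Delta s=b^{-1/2}(1_x-1_y)$. Effective resistances in $\mathbb T_L$ are bounded, so
$$\big\langle e^{\sqrt b(\psi(x)-\psi(y))}\big\rangle_w\le C.$$
For $L\ge L_0^{1/200}$ we have $b^{-1/2}\le\sigma\le L^{200\gamma}$. Markov's inequality and a union bound now give (6.1).

*Strong disorder.* Let $\beta\ge\beta_0$, and fix a large absolute $L_0$. As $\lambda\to\infty$, we have $\sigma\to0$ uniformly in $\beta\ge\beta_0$. By (2.2) and the bound $\operatorname{osc}\psi\le CL^2\|\Delta\psi\|_\infty$, (6.1) holds for all $\lambda$ above an absolute constant $\lambda_0\ge1$.

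If $C_0\ge\lambda_0e^{c_0/\beta_0}$, these two cases cover all $\lambda\ge C_0e^{-c_0/\beta}$.

### Zero boundary conditions

Let $L$ now be any large integer. Embed $\Lambda_L$ in a torus whose side is a power of two in $[4L,8L)$. Take $n$ and the admissible scales from this torus, and choose the admissible $\rho\in(L/n^{14},L/n^{13}]$. Statements (4.1)–(4.3) hold with the limiting $\kappa$, since $|\kappa-\kappa_{L'}|\le CL'^{-\alpha}$.

Near $\Lambda_L$, put $w=u-\bar\eta|x|^2/6$. Then $-\Delta w=\eta$, so $\varphi=\phi/\lambda$ has conditional law $\mu_{\Lambda_L}^{w,0}$. The variable $\bar\eta$ is independent of $u$ and is $\prec L^{-3/2}$.

Split $u$ at scale $\rho n$ and use (4.1), conditionally on $v$ and $\bar\eta$. With probability at least $1-CL^{-90}$:

- $w$ is typical on $\Lambda_{L+1}$;
- $\psi=\varphi-\kappa w$ satisfies (4.2) at every $x\in\Lambda_L$, with $U=Q_\rho(x)\cap\Lambda_L$.

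We work on this event. The boundary values of $\psi$ have $C^{1/2}$ seminorm at most $2n$. Extend them, with the same seminorm, to the surface of the real cube $[-L-1,L+1]^3$. Let $H$ be the continuum harmonic extension to the cube. The standard boundary Hölder estimate for convex domains shows that $H$ has $C^{1/2}$ seminorm at most $Cn$.

Define
$$S_\pm(x)=\pm H((1-n^{-4})x)-n^{-1}L^{-3/2}|x|^2.$$
By interior estimates for harmonic functions, on the whole cube and for $j=1,2,3$,
$$|S_\pm\mp H|\le CL^{1/2}/n,\qquad-\Delta S_\pm=6n^{-1}L^{-3/2},\qquad|\nabla^jS_\pm|\le Cn^{4j-1}L^{1/2-j}.$$

Suppose that the maximum of $\pm\psi-S_\pm$ over $\Lambda_L\cup\partial\Lambda_L$ is attained at $x\in\Lambda_L$. Apply (4.3). By the choice of $\rho$, its two error terms total at most $Cn^{-2}L^{-3/2}\rho^2$. If $|z-x|\ge\rho$, its right side would be positive, contradicting maximality. So $z\in\partial\Lambda_L$, and the maximum exceeds the value at $z$ by at most $L^{1/2}/n$. In all cases,
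$$\max_{\Lambda_L}|\psi-H|\le CL^{1/2}/n.$$

The function $\kappa(h_L-w)$ is discretely harmonic and has the same boundary values as $\psi$. It satisfies (4.2) by the maximum principle, so it obeys the same estimate. Subtracting the two estimates gives
$$\max_{\Lambda_L}|\varphi-\kappa h_L|\le CL^{1/2-\gamma}.$$
By (2.2), the left side is $\prec L^3$ without any restriction to the good event. The exceptional event therefore contributes $O(1)$ to its second moment. Since $2\gamma=10^{-7}$, this proves the theorem for $\beta<\infty$, after increasing $C_0$.

Finally, for $\beta\ge\beta_0$ and $\lambda\ge C_0$, both the constant and the threshold on $L$ are absolute. Choose $\beta_j\to\infty$ such that $\kappa(\lambda,\beta_j)$ converges. For fixed $L$, the Gibbs measures converge almost surely to the point mass at the ground state. Fatou's lemma gives the case $\beta=\infty$. ∎
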